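\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Linear-size $\ell_1$ sparsifiers in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that, given $A\in\R^{m\times n}$ and $0<\eps\le1$, finds a diagonal matrix $D\in\R_{\ge0}^{m\times m}$ with $O(\frac n{\eps^2})$ nonzero entries such that, with high probability,
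\[
(1-\eps)\|Ay\|_1\le\|DAy\|_1\le(1+\eps)\|Ay\|_1\quad\forall y\in\R^n .
\]
This size is optimal. Reis and Rothvoss (2026) proved that such a matrix exists, but their construction takes exponential time. The best size known in polynomial time was $O(\frac n{\eps^2}\log n)$. Our result extends to $\ell_p$ for every fixed $1\le p<2$.
\end{abstract}

\section{Introduction}

Let $A\in\R^{m\times n}$ have rows $A_1,\dots,A_m$, and let $p\ge1$ and $\eps>0$. An \emph{$\ell_p$ sparsifier} of $A$ is a diagonal matrix $D\in\R_{\ge0}^{m\times m}$ with
\begin{equation}\label{eq:def}
(1-\eps)\|Ay\|_p\le\|DAy\|_p\le(1+\eps)\|Ay\|_p\quad\forall y\in\R^n,
\end{equation}
and its \emph{size} is its number of nonzero entries. Two basic questions are how small a sparsifier can be and how quickly a small one can be found. For $p=2$, Batson, Spielman and Srivastava~\cite{BSS} answered both at once, with a polynomial-time construction of size $O(\frac n{\eps^2})$.

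For $p=1$, the function $\|Ay\|_1$ is the support function of the zonotope $\sum_i[-A_i,A_i]$, so \eqref{eq:def} asks for a nearby zonotope with few segments. After work of Schechtman~\cite{Sch} and of Bourgain, Lindenstrauss and Milman~\cite{BLM}, Talagrand~\cite{Tal} obtained size $O(\frac n{\eps^2}\log n)$. Cohen and Peng~\cite{CP} reached this size efficiently by sampling rows independently. The logarithm is unavoidable for independent sampling, by the coupon collector bound.

Reis and Rothvoss~\cite{RR} recently proved that size $O(\frac n{\eps^2})$ is always possible. For $\eps>1/\sqrt n$ this is optimal, already for incidence matrices of graphs~\cite{AKW}. Their theorem has since been extended to sums of seminorms~\cite{BBCPRZ} and to other exponents~\cite{DKa,SZ}, and has been adapted to abelian Cayley graphs~\cite{BKMT}. However, the construction in \cite{RR} takes time $2^m$ times a polynomial, because it must test whether one zonotope contains another. That test is $\mathbf{coNP}$-complete~\cite{KA}. Finding linear-size $\ell_1$ sparsifiers in polynomial time is stated as an open problem in~\cite{ERRS}. To our knowledge it was open even for constant $\eps$.

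The work closest to ours in method is that of Dai and Kosov~\cite{DKb}. Under a Nikolskii-type condition, they prove the existence of an equal-weight sample that works for all $p\in[1,2]$ simultaneously. For a single exponent this yields sparsifiers of size $O(\frac n{\eps^2}\log^3\frac2\eps)$. Their proof applies the Lov\'asz local lemma to local approximations of a tent function. These approximations come from rounding odd integer coefficients and from a bounded-degree matrix approximation that rests on the theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

\subsection{Our contribution}

We show that the optimal size can be reached efficiently.

\begin{theorem}\label{thm:l1}
There is a randomized polynomial-time algorithm that, given $A\in\R^{m\times n}$ and $0<\eps\le1$, returns a diagonal matrix $D\in\R^{m\times m}_{\ge0}$ with $O(\frac n{\eps^2})$ nonzero entries such that, with probability at least $1-\frac1m$,
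\[
(1-\eps)\|Ay\|_1\le\|DAy\|_1\le(1+\eps)\|Ay\|_1\quad\forall y\in\R^n .
\]
\end{theorem}

Comparing support functions gives the geometric form.

\begin{theorem}\label{thm:zon}
Given the generators of a zonotope $Z\subseteq\R^n$ and $0<\eps\le1$, one can compute in randomized polynomial time a zonotope $Z'$ with $O(\frac n{\eps^2})$ segments such that $(1-\eps)Z\subseteq Z'\subseteq(1+\eps)Z$ with high probability.
\end{theorem}

The proof also covers every exponent between this case and that of \cite{BSS}.

\begin{theorem}\label{thm:lp}
Fix $1\le p<2$. There is a randomized polynomial-time algorithm that, given $A\in\R^{m\times n}$ and $0<\eps\le1$, returns a diagonal matrix $D\in\R^{m\times m}_{\ge0}$ with $O_p(\frac n{\eps^2})$ nonzero entries that satisfies \eqref{eq:def} with probability at least $1-\frac1m$.
\end{theorem}

Running times count operations on real numbers, including powers and samples from standard distributions. We have not optimized the degree of the polynomial. The algorithm never verifies \eqref{eq:def}, which is why the hardness of zonotope containment does not affect it. We do not obtain a deterministic algorithm, nor one for general sums of seminorms. The proof does not use the existence theorem of \cite{RR}, so it also gives a new proof of that theorem.

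\subsection{Overview}

Take $p=1$ and put $L=m/n$. As in \cite{RR}, we repeatedly delete a constant fraction of the rows. For this it suffices to find $x\in[-1,1]^m$, with many entries equal to $-1$, such that
\begin{equation}\label{eq:goal}
\Big|\sum_i x_i|\ip{A_i}y|\Big|\le O(L^{-1/2})\,\|Ay\|_1\quad\forall y\in\R^n .
\end{equation}
Random signs on a suitable half of the rows miss this by a factor $\sqrt{\log n}$. Informally, a vector $Ay$ concentrated on $kL$ rows has only about $k$ degrees of freedom, but it takes $k\log(n/k)$ bits to say where they are.

We therefore cut such vectors into pieces, called \emph{atoms}, that can be found by a random exploration from one starting point. Each atom has a \emph{cost} $\ell$, and the exploration finds it with probability at least $e^{-\ell}/n$. We require that $x$ have correlation $O(\sqrt\ell)$ with every normalized atom of cost $\ell$. Atoms of cost $O(\log m)$ can be listed in polynomial time and given as constraints to the random walk of Lovett and Meka~\cite{LM}. The constraints for all other atoms hold with high probability because the output of the walk is subgaussian. Enforcing only the short constraints is an idea familiar from~\cite{BL,HSS}.

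The main task is to deduce \eqref{eq:goal} from these constraints. We write the vector in question as $Kc$, where $K$ has $O(n)$ columns and $c$ is close to a sparse integer vector. If $c$ had random signs, columns with little overlap would hardly interact, and $Kc$ would split into local pieces. For general $c$, many tiny interactions can add up. Random rounding of the odd coefficients, one binary digit at a time, expresses $c$ as a sum of vectors with random signs and geometrically shrinking supports. We assemble these layers from the top down and discard small entries after each step. The total cost is then proportional to the sparsity of $c$.

We take from Dai and Kosov~\cite{DKb} the plan of approximating a fixed Lipschitz profile by local pieces, and the rounding of odd coefficients. We replace their bounded-degree approximation by a count of spanning trees, which makes the pieces efficiently samplable and their cost independent of $L$. This count, together with the representation in Section~\ref{sec:rep} and the clipping in Lemma~\ref{lem:round}, avoids all logarithmic losses in $\eps$.

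\section{Preliminaries}

\paragraph{Notation.}
Throughout, $p\in[1,2)$ is fixed. The letter $C$ denotes a constant that depends only on $p$ and may change from line to line. Fix an integer $d\ge3$ with
\[
\alpha:=\frac{2d-1}{d+1}>p ,
\]
and note that $\alpha<2$. For $p=1$ one may take $d=3$. Define
\[
\tau(u):=\min\{(|u|-1)_+,1\},\qquad \psi(u):=\min\{|u|^\alpha,|u|^{1/d}\},\qquad \Psi(v):=\sum_i\psi(v_i).
\]
We apply $\tau$ and $|\cdot|^p$ to vectors coordinatewise. Since $1/d<p<\alpha$, there are constants $0<\kappa_1,\kappa_2<\infty$ with
\begin{equation}\label{eq:mellin}
\int_0^\infty\tau(u/h)h^{p-1}\,dh=\kappa_1|u|^p,\qquad \int_0^\infty\psi(u/h)h^{p-1}\,dh=\kappa_2|u|^p .
\end{equation}
For $k\ge0$ and $0<\eta\le1$ we also have
\begin{equation}\label{eq:psi}
\Psi(2^kv)\le2^{\alpha k}\Psi(v),\qquad |\{i:|v_i|>\eta\}|\le\eta^{-\alpha}\Psi(v).
\end{equation}

\paragraph{Spectral sparsification.}
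We use the extension of \cite{BSS} to matrices of arbitrary rank.

\begin{theorem}[de Carli Silva, Harvey, Sato~\cite{CHS}]\label{thm:bss}
Given positive semidefinite $B_1,\dots,B_m\in\R^{n\times n}$ with sum $B$, one can compute in polynomial time multipliers $\lambda_i\ge0$, only $O(n)$ of them nonzero, with $\frac12B\preceq\sum_i\lambda_iB_i\preceq\frac32B$.
\end{theorem}

\paragraph{Discrepancy theory.}
Our colorings come from the following algorithm.

\begin{theorem}[Lovett, Meka~\cite{LM}]\label{thm:lm}
Let $v_1,\dots,v_k\in\R^m$, let $\lambda_j\ge0$ satisfy $\sum_je^{-\lambda_j^2/16}\le m/16$, and let $0<\delta<0.1$. There is a randomized algorithm, running in time polynomial in $m$, $k$ and $1/\delta$, whose output $x\in\R^m$ has the following properties.
\begin{enumerate}
\item[(a)] With probability at least $0.1$, we have $x\in[-1,1]^m$, $|\ip x{v_j}|\le\lambda_j\|v_j\|_2$ for all $j$, and $|x_i|\ge1-\delta$ for at least $m/2$ indices.
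\item[(b)] For every fixed $v\in\R^m$ and $\lambda\ge0$, $\Prob[|\ip xv|>\lambda\|v\|_2]\le2e^{-\lambda^2/16}$.
\end{enumerate}
\end{theorem}

Part (a) is their main partial coloring lemma, and (b) is immediate from their algorithm. Its output is a sum of $T$ steps. Given the past, each step is $\gamma$ times a standard Gaussian vector in some subspace, and $T\gamma^2=16/3$. Hence $\E e^{\ip xv}\le e^{8\|v\|_2^2/3}$ for all $v$, which gives (b).

\paragraph{Probability.}
For independent uniform signs $\xi_j$ one has $\E(\sum_j\xi_jb_j)^4\le3(\sum_jb_j^2)^2$. For independent centered random variables $X_j$, Rosenthal's inequality~\cite{Ros} states that
\begin{equation}\label{eq:ros}
\E\Big(\sum_jX_j\Big)^{2d}\le C\Big(\sum_j\E X_j^2\Big)^d+C\sum_j\E X_j^{2d}.
\end{equation}

\paragraph{Spanning trees.}
For a multigraph $G$ with edge weights $w_e\ge0$, let $T(G)$ be the sum of $\prod_{e\in F}w_e$ over all spanning trees $F$. The following bound is known; see~\cite{OT}.

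\begin{lemma}\label{lem:trees}
If $G$ has $k$ vertices and all its cuts have weight at least $\theta$, then $T(G)\ge(\theta/2)^{k-1}$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Summing over edges that are not loops, we have $(k-1)T(G)=\sum_ew_eT(G/e)$ and $\sum_ew_e\ge k\theta/2$. Every cut of the contraction $G/e$ is a cut of $G$, so $T(G/e)\ge(\theta/2)^{k-2}$.
\end{proof}

\section{Atoms}\label{sec:atoms}

Call a matrix \emph{$L$-bounded} if its rows have Euclidean norm at most $1$ and its columns have Euclidean norm at most $\sqrt L$. In Sections~\ref{sec:atoms}--\ref{sec:norms} we fix an $L$-bounded matrix $K\in\R^{m\times n}$. For an integer $g\ge0$, let $K^{j,g}$ be the $j$th column of $K$ with all entries of absolute value greater than $2^{-g}$ replaced by zero. In particular, $K^{j,0}$ is the column itself.

\subsection{Clusters}

We will define two kinds of \emph{objects}, leaves and atoms. Each object $a$ has a \emph{vector} $v_a\in\R^m$, a \emph{footprint} $\phi_a\in[0,1]^m$ and a \emph{cost} $\ell(a)\ge1$. Objects are formal expressions, so two objects that are built differently are distinct even if their vectors agree. For a finite set $\cA$ of objects, $v_\cA$, $\phi_\cA$ and $\ell(\cA)$ denote the sums over $\cA$.

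\begin{definition}
Let $s\ge0$ be an integer. A finite nonempty set $\cC$ of objects is an \emph{$s$-cluster} if $\ip{\phi_\cA}{\phi_{\cC\setminus\cA}}\ge2^{-s}L$ whenever $\emptyset\ne\cA\subsetneq\cC$. We write
\[
\ell_s(\cC):=\ell(\cC)+(2s+1)|\cC|+2^{-s}\|\phi_\cC\|_1/L .
\]
\end{definition}

Clusters are found by the splitting procedure that Bencz\'ur and Karger~\cite{BK} use for strong components.

\begin{lemma}\label{lem:partition}
Every finite set $\cA$ of objects has a partition into $s$-clusters, depending only on the footprints, such that
\[
\sum_{\cC\ne\cC'}\ip{\phi_\cC}{\phi_{\cC'}}\le2^{1-s}L|\cA| ,
\]
where the sum is over ordered pairs of parts.
\end{lemma}
\begin{proof}
While some part is not an $s$-cluster, split it along a cut that violates the definition. There are at most $|\cA|$ splits, and each adds less than $2\cdot2^{-s}L$ to the sum.
\end{proof}

\begin{definition}
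A \emph{leaf} is a triple $(j,\sigma,g)$ with $j\in[n]$, $\sigma\in\{-1,1\}$ and $g\in\Z_{\ge0}$. Its vector is $\sigma K^{j,g}$, its footprint is $(K_{ij}^2)_{i\in[m]}$, and its cost is $g+2$.

\emph{Atoms} are built by finitely many applications of the following rules, in which $s,t\in\Z_{\ge0}$.
\begin{enumerate}
\item[(A)] An $s$-cluster $\cC$ of leaves gives an atom of cost $\ell_s(\cC)+2s+t+3$. Its vector equals $2^tv_\cC$ on the rows where $\phi_\cC(i)\ge2^{-s}$, and is zero elsewhere.
\item[(B)] An $s$-cluster $\cC$ of atoms gives an atom of cost $\ell_s(\cC)+2s+t+3$. If $t=0$, its vector is $v_\cC$. If $t\ge1$, its vector is $v_\cC$ with all entries of absolute value at most $2^{-t}$ replaced by zero.
\item[(C)] An atom $b$ and a sign $\sigma$ give an atom of cost $\ell(b)+t+3$ with vector $\sigma\tau(2^{-t}v_b)$.
\end{enumerate}
The footprint of an atom is the indicator of the support of its vector.
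\end{definition}

\subsection{Counting and listing atoms}

\begin{proposition}\label{prop:list}
We have $\sum_ae^{-\ell(a)}\le n$, where the sum is over all atoms. For any $B\ge1$, the atoms of cost at most $B$ can be listed in time polynomial in $m$, $n$ and $e^B$, with failure probability at most $e^{-B}$.
\end{proposition}
\begin{proof}
Put $\phi_a(0):=1/n$ for every object. This extra coordinate is not included in norms or inner products. We define random procedures $\textsc{Leaf}(i)$ and $\textsc{Atom}(i)$ for $i\in\{0,\dots,m\}$. They may fail, and we count nontermination as failure. By a \emph{geometric} integer we mean one that equals $k\ge0$ with probability $2^{-k-1}$.

The procedure $\textsc{Leaf}(i)$ picks $j$ with probability $K_{ij}^2$ if $i\ge1$, failing with the remaining probability, and picks $j$ uniformly if $i=0$. It then picks a uniform sign $\sigma$ and a geometric $g$, and returns $(j,\sigma,g)$.

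The procedure $\textsc{Atom}(i)$ picks one of the three rules uniformly, and a geometric $t$. For rule (C), it picks a uniform sign and calls $\textsc{Atom}(i)$ to obtain $b$. For rules (A) and (B), it picks a geometric $s$ and grows a tree of objects. Here $X$ denotes $\textsc{Leaf}$ for rule (A) and $\textsc{Atom}$ for rule (B). The root is the output of $X(i)$. Every object $b$ in the tree gets a Poisson number of children, with mean
\[
\mu_b:=2^{-s}\|\phi_b\|_1/L .
\]
Each child is the output of $X(i')$, where $i'\in[m]$ is drawn independently with probability $\phi_b(i')/\|\phi_b\|_1$. If the tree is finite and its objects are distinct and form an $s$-cluster, the corresponding atom is returned. Otherwise, or if any call fails, the procedure fails.

\medskip\noindent{\bf Claim.} \emph{Started from $i$, the appropriate procedure returns the object $a$ with probability at least $\phi_a(i)e^{-\ell(a)}$.}

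\medskip\noindent{\bf Proof of Claim.}
For leaves this is immediate. For atoms we use induction on the depth of the expression. For rule (C), the random choices have probability $\frac16 2^{-t-1}\ge e^{-t-3}$, and $\phi_a\le\phi_b$.

Now let $a$ be built from an $s$-cluster $\cC$, and put $w_{bb'}:=\ip{\phi_b}{\phi_{b'}}/L$. By induction, a given child of $b\in\cC$ equals $b'\in\cC$ with probability at least $\ip{\phi_b}{\phi_{b'}}e^{-\ell(b')}/\|\phi_b\|_1$. Since the number of children is Poisson, the children of $b$ are exactly the members of a given set $\cA\subseteq\cC$ with probability at least
\[
e^{-\mu_b}\prod_{b'\in\cA}2^{-s}w_{bb'}e^{-\ell(b')}.
\]
Different rooted spanning trees of $\cC$ are disjoint outcomes. We sum over them and apply Lemma~\ref{lem:trees} with $\theta=2^{-s}$. The probability of growing exactly $\cC$ is then at least
\[
\phi_\cC(i)\;\exp\Big(-\ell(\cC)-\sum_{b\in\cC}\mu_b\Big)\,\big(2^{-s}\cdot2^{-s-1}\big)^{|\cC|-1}\ \ge\ \phi_\cC(i)\,e^{-\ell_s(\cC)} .
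\]
Under both rules, $\phi_\cC(i)\ge2^{-s}\phi_a(i)$. The rule and the parameters $s,t$ are chosen with probability $\frac1{12}2^{-s-t}$. Multiplying these bounds proves the claim. \hfill$\diamond$

\medskip
Thus $\textsc{Atom}(0)$ returns each atom $a$ with probability at least $e^{-\ell(a)}/n$, which proves the first assertion.

A run that returns $a$ makes one call for each node of the expression for $a$. It therefore makes at most $\ell(a)$ calls, and all its parameters $g,s,t$ are at most $\ell(a)$. So we may abort a run as soon as one of these quantities exceeds $B$. A run then takes polynomial time, even if clusters are checked by brute force. There are at most $ne^B$ atoms of cost at most $B$. After $\lceil ne^B(2B+\log n)\rceil$ runs, the probability of having missed one is at most $e^{-B}$. Finally, discard duplicates and atoms of larger cost.
\end{proof}

\section{Approximation by atoms}\label{sec:approx}

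We now show that a combination of few columns can be approximated by cheap atoms with almost disjoint supports. The cost does not depend on $m$, $n$ or $L$.

\begin{proposition}\label{prop:approx}
Let $f=\sum_jz_jK^{j,g_j}$, where each $z_j$ is an integer divisible by $2^{\lceil g_j/2\rceil}$. Suppose that $N>0$ satisfies
\[
\sum_j|z_j|^{1/d}\le N\qquad\text{and}\qquad|\{i:|f_i|>\eta\}|\le\eta^{-2d}LN\quad\forall\,0<\eta\le1 .
\]
Then for every integer $q\ge1$ there is a finite set $\cU$ of atoms such that
\begin{enumerate}
\item[(a)] $\ell(\cU)\le CqN$ and $\|\phi_\cU\|_1\le2^{Cq}LN$;
\item[(b)] $\sum_i\phi_\cU(i)(\phi_\cU(i)-1)\le C8^{-q}LN$;
\item[(c)] $|f_i-v_\cU(i)|\le\frac14$ for all but $C8^{-q}LN$ rows $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
We construct $\cU$ at random and bound the four quantities in (a)--(c) in expectation. Markov's inequality then gives one outcome that satisfies all the bounds. Put $\eta_r:=8^{-q-r}$ for $r\ge0$.

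\medskip\noindent{\bf Step 1: Rounding.}
Let $z^{(0)}:=z$. Given $z^{(r)}\in2^r\Z^n$, let $O_r$ be the set of $j$ for which $z_j^{(r)}/2^r$ is odd. Draw independent uniform signs $\xi_j^{(r)}$ for $j\in O_r$, put $\xi^{(r)}_j:=0$ for all other $j$, and set
\[
z^{(r+1)}:=z^{(r)}-2^r\xi^{(r)},\qquad f^{(r)}:=\sum_jz_j^{(r)}K^{j,g_j}.
\]
Each coordinate of $z^{(r)}$ is a martingale that never changes sign and stays at zero once it gets there. Hence $\Prob[z_j^{(r)}\ne0]\le\min\{1,2^{-r}|z_j|\}\le(2^{-r}|z_j|)^{1/d}$. So almost surely $z^{(r)}=0$ for all large $r$, and
\begin{equation}\label{eq:odd}
\E|O_r|\le2^{-r/d}N .
\end{equation}
By the divisibility assumption, $g_j\le2r$ for all $j\in O_r$.

Martingale increments are orthogonal, so $\E\|f-f^{(r)}\|_2^2\le\sum_{r'<r}4^{r'}L\,\E|O_{r'}|\le4^rLN$. Together with the assumption on $f$, this gives
\begin{equation}\label{eq:large}
\E\,|\{i:|f^{(r)}_i|>\eta_r/2\}|\le(4/\eta_r)^{2d}LN+(4/\eta_r)^24^rLN\le C\eta_r^{-2d}LN .
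\end{equation}

\medskip\noindent{\bf Step 2: Atoms for one layer.}
Fix $r$ and let $2^{-s}=\eta_r^8$. Use Lemma~\ref{lem:partition} to partition the leaves $(j,\xi^{(r)}_j,g_j)$, $j\in O_r$, into $s$-clusters. Footprints do not depend on signs, so the resulting partition of $O_r$ can be chosen before $\xi^{(r)}$ is drawn. Apply rule (A) with $t=r$ to each cluster, and let $\cN_r$ be the resulting set of atoms. A leaf has $\|\phi_a\|_1\le L$ and here has cost at most $2r+2$. Hence
\begin{equation}\label{eq:layer}
|\cN_r|\le|O_r|,\qquad\ell(\cN_r)\le C(q+r)|O_r|,\qquad\|\phi_{\cN_r}\|_1\le\eta_r^{-8}L|O_r| .
\end{equation}

Let $e^{(r)}:=f^{(r)}-f^{(r+1)}-v_{\cN_r}$. Given $z^{(r)}$, the entry $e^{(r)}_i$ is a sum with independent random signs. Its variance is at most $4^rV_i$, where
\[
V_i:=\sum_{\cC:\ \phi_\cC(i)<2^{-s}}\phi_\cC(i).
\]
Expanding the square and using Lemma~\ref{lem:partition},
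\[
\sum_iV_i^2\le2^{-s}\sum_\cC\|\phi_\cC\|_1+\sum_{\cC\ne\cC'}\ip{\phi_\cC}{\phi_{\cC'}}\le3\eta_r^8L|O_r| .
\]
Thus $\E\|e^{(r)}\|_4^4\le9\cdot16^r\eta_r^8LN$. Since $16^r\le\eta_r^{-2}$, we obtain
\begin{equation}\label{eq:layererror}
\E\,|\{i:|e^{(r)}_i|>\eta_r/4\}|\le C\eta_r^2LN .
\end{equation}

\medskip\noindent{\bf Step 3: Assembling the layers.}
We define sets of atoms $\cU_r$ by downward induction. Put $\cU_r:=\emptyset$ whenever $z^{(r)}=0$. Otherwise let
\[
\cA_r:=\cN_r\cup\cU_{r+1},
\]
and partition $\cA_r$ into $s$-clusters with $2^{-s}=\eta_r^{3d}$. Apply rule (B) with $2^{-t}=\eta_r$ to each cluster, and let $\cU_r$ be the resulting set. We will take $\cU:=\cU_0$.

We have $|\cU_r|\le|\cA_r|\le\sum_{r'\ge r}|O_{r'}|$, so $\E|\cA_r|\le C2^{-r/d}N$ by \eqref{eq:odd}. Let $Y_r:=\sum_{\cC\ne\cC'}\ip{\phi_\cC}{\phi_{\cC'}}$, summed over the clusters of $\cA_r$. Then
\begin{equation}\label{eq:collide}
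\sum_i\phi_{\cU_r}(i)(\phi_{\cU_r}(i)-1)\le Y_r,\qquad\E Y_r\le C\eta_r^{3d}LN .
\end{equation}
For $r=0$ this gives (b).

Call a row $i$ \emph{exceptional} if, for some $r$, either $|e_i^{(r)}|>\eta_r/4$ or $i$ lies in the footprints of two different clusters of $\cA_r$. By \eqref{eq:layererror} and \eqref{eq:collide}, the expected number of exceptional rows is at most $C8^{-q}LN$. We claim that every other row satisfies, for all $r$,
\begin{equation}\label{eq:invariant}
|f_i^{(r)}-v_{\cA_r}(i)|\le\eta_r/2\qquad\text{and}\qquad|f_i^{(r)}-v_{\cU_r}(i)|\le2\eta_r .
\end{equation}
For large $r$ all terms vanish. The second inequality for $r+1$ implies the first for $r$, because $2\eta_{r+1}+\eta_r/4=\eta_r/2$. At most one cluster of $\cA_r$ is nonzero in row $i$, so rule (B) changes the total in that row by at most $\eta_r$. This gives the second inequality for $r$. As $2\eta_0\le\frac14$, we have proved (c).

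\medskip\noindent{\bf Step 4: Supports and cost.}
Suppose that $i$ is not exceptional and $\phi_{\cU_r}(i)\ge1$. Then $|v_{\cA_r}(i)|>\eta_r$, and so $|f_i^{(r)}|>\eta_r/2$ by \eqref{eq:invariant}. Every integer $\mu\ge1$ satisfies $\mu\le1+\mu(\mu-1)$. Hence \eqref{eq:large}, \eqref{eq:collide} and the bound on exceptional rows give
\[
\E\|\phi_{\cU_r}\|_1\le C\eta_r^{-2d}LN .
\]
For $r=0$ this is the support bound in (a). Together with \eqref{eq:layer} and $d\ge3$, it also gives $\eta_r^{3d}\,\E\|\phi_{\cA_r}\|_1\le C\eta_rLN$. By the definition of the cost in rule (B),
\[
\ell(\cU_r)\le\ell(\cU_{r+1})+\ell(\cN_r)+C(q+r)|\cA_r|+\eta_r^{3d}\|\phi_{\cA_r}\|_1/L .
\]
Summing over $r$ and taking expectations,
\[
\E\,\ell(\cU_0)\le C\sum_{r\ge0}\big((q+r)2^{-r/d}+\eta_r\big)N\le CqN . \qedhere
\]
\end{proof}

\section{From atoms to norms}\label{sec:norms}

The goal of this section is the following deterministic statement.

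\begin{theorem}\label{thm:tests}
Let $K$ be $L$-bounded, and suppose that $x\in\R^m$ and $\lambda>0$ satisfy
\begin{equation}\label{eq:pass}
|\ip x{v_a}|\le\lambda\sqrt{\ell(a)}\,\|v_a\|_2\qquad\text{for every atom }a .
\end{equation}
Then for all $c\in\R^n$,
\[
\big|\ip x{|Kc|^p}\big|\le C\lambda\Big(\sqrt L\,\|c\|_p^p+\frac{\|Kc\|_p^p}{\sqrt L}\Big).
\]
\end{theorem}

We first pass from real coefficients to integers. A small coefficient is either dropped or, rarely, replaced by a large integer. Its column is clipped so that this does not create large errors.

\begin{lemma}\label{lem:round}
For every $c\in\R^n$ there are integers $g_j\ge0$ and random integers $z_j$, divisible by $2^{\lceil g_j/2\rceil}$, such that $e:=\sum_jz_jK^{j,g_j}-Kc$ satisfies
\[
\E e_i^2\le C\quad\forall i,\qquad\E\sum_ie_i^{2d}\le CL\Psi(c),\qquad\E\sum_j|z_j|^{1/d}\le C\Psi(c).
\]
\end{lemma}
\begin{proof}
If $c_j=0$, put $z_j=g_j=0$ and omit $j$ from all sums. If $|c_j|>1$, put $\gamma_j:=0$. Otherwise let $\gamma_j$ be the largest integer with $|c_j|\le2^{-(d+1)\gamma_j}$. In both cases,
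\begin{equation}\label{eq:gamma}
2^{-(2d-1)\gamma_j}\le C\psi(c_j).
\end{equation}
Put $g_j:=d\gamma_j$. Independently for each $j$, round $c_j$ to one of the two nearest multiples of $2^{(d-1)\gamma_j}$, so that the result $z_j$ has mean $c_j$. The required divisibility holds because $d-1\ge d/2$.

If $|c_j|>1$, then $|z_j|\le2|c_j|$. Otherwise $z_j$ is nonzero with probability at most $2^{-2d\gamma_j}$, and $|z_j|^{1/d}\le2^{\gamma_j}$. With \eqref{eq:gamma}, this proves the third bound.

Fix a row $i$. The mean of $e_i$ comes only from clipped entries, for which $\gamma_j\ge1$ and $|K_{ij}|>2^{-d\gamma_j}$. Therefore
\[
|\E e_i|\le\sum_{j:\gamma_j\ge1}K_{ij}^2\,2^{d\gamma_j}|c_j|\le\sum_jK_{ij}^2\,2^{-\gamma_j}.
\]
Moreover, $e_i-\E e_i$ is the sum of the independent centered variables $X_j:=(z_j-c_j)K^{j,g_j}(i)$. They satisfy $|X_j|\le2^{-\gamma_j}$ and $\E X_j^2\le K_{ij}^2\,4^{-\gamma_j}$. We apply \eqref{eq:ros}, and then Jensen's inequality with $\sum_jK_{ij}^2\le1$, to get
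\[
\E e_i^{2d}\le C\sum_jK_{ij}^2\,2^{-2d\gamma_j}.
\]
The right side is at most $C$, which gives the first bound. Summing over $i$ and using \eqref{eq:gamma} gives the second.
\end{proof}

Next we approximate $\tau(Kc)$. It is essential that the cost grows like $2^{\alpha k}$ with $\alpha<2$, while the squared error decays like $4^{-k}$.

\begin{lemma}\label{lem:ramp}
Let $c\ne0$, $f:=Kc$ and $N:=\Psi(c)+\Psi(f)/L$. For every integer $k\ge0$ there is a finite set $\cU^k$ of atoms with
\[
\ell(\cU^k)\le C(k+1)2^{\alpha k}N,\qquad\|\phi_{\cU^k}\|_1\le2^{C(k+1)}LN,
\]
such that $w^k:=\sum_{a\in\cU^k}\tau(2^{-k}v_a)$ satisfies $\|w^k-\tau(f)\|_2^2\le C4^{-k}LN$.
\end{lemma}
\begin{proof}
Let $S:=\{i:|f_i|>\frac12\}$. By \eqref{eq:psi}, $|S|\le4LN$. Apply Lemma~\ref{lem:round} to $2^kc$. By Markov's inequality and \eqref{eq:psi}, some outcome $\tilde f:=\sum_jz_jK^{j,g_j}=2^kf+e$ satisfies
\begin{equation}\label{eq:outcome}
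\sum_{i\in S}e_i^2\le CLN,\qquad\sum_ie_i^{2d}\le C2^{\alpha k}LN,\qquad\sum_j|z_j|^{1/d}\le C2^{\alpha k}N .
\end{equation}
If $|\tilde f_i|>\eta$, then $2^k|f_i|>\eta/2$ or $|e_i|>\eta/2$. For $0<\eta\le1$, the number of such rows is at most $C\eta^{-2d}2^{\alpha k}LN$, by \eqref{eq:psi} and \eqref{eq:outcome}. So Proposition~\ref{prop:approx} applies to $\tilde f$, with $C2^{\alpha k}N$ in place of $N$. Let $\cU^k$ be the set it gives for $q=2k+1$. Part (a) gives the bounds on cost and support, and the bounds in (b) and (c) are at most $C4^{-k}LN$.

Write $\mu_i:=\phi_{\cU^k}(i)$. A row with $\mu_i\ge2$ contributes at most $\mu_i^2\le2\mu_i(\mu_i-1)$ to $\|w^k-\tau(f)\|_2^2$, and any other row contributes at most $1$. So we may ignore the rows with $\mu_i\ge2$ and the rows excluded in (c). In each remaining row,
\[
w_i^k=\tau(f_i+\delta_i)\quad\text{for some }\delta_i\text{ with }|\delta_i|\le2^{-k}(|e_i|+\tfrac14).
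\]
As $\tau$ is $1$-Lipschitz, the remaining rows in $S$ contribute at most $C4^{-k}LN$. For a remaining row outside $S$, both $w_i^k$ and $\tau(f_i)$ vanish unless $2^{-k}|e_i|>\frac14$. By \eqref{eq:outcome}, this happens for at most $C2^{-2dk}2^{\alpha k}LN\le C4^{-k}LN$ rows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tests}]
We may assume $c\ne0$. Keep the notation of Lemma~\ref{lem:ramp}, and put $\cU^{-1}:=\emptyset$ and $w^{-1}:=0$. Since $\|\tau(f)\|_2^2\le\Psi(f)\le LN$, we have
\[
\|w^k-w^{k-1}\|_2^2\le C4^{-k}LN\quad\forall k\ge0,\qquad\text{and}\qquad w^k\to\tau(f).
\]

Fix $k$. Apply rule (C) to each atom of $\cU^k$ with $(\sigma,t)=(1,k)$, and to each atom of $\cU^{k-1}$ with $(\sigma,t)=(-1,k-1)$. The resulting set $\cA$ has $v_\cA=w^k-w^{k-1}$, and
\[
|\cA|\le C(k+1)2^{\alpha k}N,\qquad\ell(\cA)\le C(k+1)^22^{\alpha k}N,\qquad\|\phi_\cA\|_1\le2^{C(k+1)}LN .
\]
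Partition $\cA$ into $s$-clusters, where $s$ is a sufficiently large constant multiple of $k+1$. Rule (B) with $t=0$ turns each cluster $\cC$ into an atom $a_\cC$ with vector $v_\cC$, and
\[
\sum_\cC\ell(a_\cC)\le C(k+1)^22^{\alpha k}N .
\]
The atoms in $\cA$ have entries in $[-1,1]$, so $|v_\cC|\le\phi_\cC$ coordinatewise. By Lemma~\ref{lem:partition},
\[
\sum_\cC\|v_\cC\|_2^2\le\|v_\cA\|_2^2+\sum_{\cC\ne\cC'}\ip{\phi_\cC}{\phi_{\cC'}}\le C4^{-k}LN .
\]
Now \eqref{eq:pass} and the Cauchy--Schwarz inequality give
\[
|\ip x{w^k-w^{k-1}}|\le\lambda\sum_\cC\sqrt{\ell(a_\cC)}\,\|v_\cC\|_2\le C\lambda(k+1)2^{-(1-\alpha/2)k}\sqrt L\,N .
\]
This is summable in $k$ because $\alpha<2$. Hence
\[
|\ip x{\tau(Kc)}|\le C\lambda\sqrt L\,\big(\Psi(c)+\Psi(Kc)/L\big).
\]
Apply this to $c/h$ and integrate against $h^{p-1}\,dh$. The theorem follows from \eqref{eq:mellin}.
\end{proof}

\section{Short representations}\label{sec:rep}

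To use Theorem~\ref{thm:tests}, we need to write the vectors $Ay$ in the form $Kc$ with $c$ small. A spectral sparsifier supplies $O(n)$ columns, but the coefficients need not be small for every $y$. We use about $L$ spectral sparsifiers and show that the coefficients are small on average over them.

\begin{proposition}\label{prop:rep}
Let $A\in\R^{M\times n}$ have rank $n$, and suppose that $L:=M/n\ge3$. In polynomial time one can compute a set $I\subseteq[M]$ with $|I|\ge M/4$, and $L$-bounded matrices $K^1,\dots,K^R$ with rows indexed by $I$, with the following properties. They have $O(M)$ columns in total, and for every $y\in\R^n$ there are vectors $c^1,\dots,c^R$ with
\[
\frac1R\sum_{\rho=1}^R|(K^\rho c^\rho)_i|^p=L\,|\ip{A_i}y|^p\quad\forall i\in I,\qquad\frac1R\sum_{\rho=1}^R\|c^\rho\|_p^p\le C\|Ay\|_p^p .
\]
\end{proposition}
\begin{proof}
{\bf Step 1: Change of density.}
We use the Lewis weight iteration of \cite{CP}, with a lower cutoff. For $\omega\in[1/L,1]^M$, define
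\[
Q(\omega):=\sum_i\omega_i^{1-2/p}A_iA_i^\top,\qquad F(\omega)_i:=\max\big\{(A_i^\top Q(\omega)^{-1}A_i)^{p/2},\,1/L\big\}.
\]
Since $Q(\omega)\succeq A^\top A$, the map $F$ sends $[1/L,1]^M$ to itself. It is Lipschitz with constant $1-p/2\le\frac12$ in the metric $\|\log\omega-\log\omega'\|_\infty$. So $O(\log\log M)$ iterations produce $\omega$ with $\frac12\le F(\omega)_i/\omega_i\le2$ for all $i$.

Put $u_i:=\omega_i^{-1/p}Q(\omega)^{-1/2}A_i$ and $\bar y:=Q(\omega)^{1/2}y$. Then
\[
\sum_i\omega_iu_iu_i^\top=I_n,\qquad\|u_i\|_2\le2,\qquad|\ip{A_i}y|^p=\omega_i|\ip{u_i}{\bar y}|^p .
\]
If $\omega_i>2/L$, then $F(\omega)_i>1/L$ and hence $\|u_i\|_2\ge\frac12$. Taking traces shows that these rows have total weight at most $4n$. Thus $\sum_i\omega_i\le6n$, and $I_0:=\{i:\omega_i\le12/L\}$ has at least $M/2$ elements.

\medskip\noindent{\bf Step 2: Many spectral sparsifiers.}
Let $R:=\lfloor L/3\rfloor\ge L/6$. We construct $w^1,\dots,w^R\in[0,3]^M$, each with $O(n)$ nonzero entries, such that
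\begin{equation}\label{eq:frames}
\tfrac14I_n\preceq S_\rho:=\sum_jw_j^\rho u_ju_j^\top\preceq\tfrac32I_n\quad\forall\rho,\qquad\sum_\rho w_j^\rho\le4L\omega_j\quad\forall j .
\end{equation}
Greedily partition $[M]$ into at most $6n+1$ buckets, each of $\omega$-weight at most $2$. Let $E_j$ be the diagonal matrix, indexed by the buckets, with a single $1$ at the bucket of $j$.

In round $\rho$, call $j$ \emph{available} if $\sum_{\rho'<\rho}w_j^{\rho'}<L\omega_j$. The unavailable rows satisfy
\[
\sum_{j\text{ unavailable}}\omega_ju_ju_j^\top\preceq\frac1L\sum_{\rho'<\rho}S_{\rho'}\preceq\frac12I_n .
\]
Apply Theorem~\ref{thm:bss} to the block diagonal matrices $\omega_j(u_ju_j^\top\oplus E_j)$ with $j$ available. Put $w_j^\rho:=\lambda_j\omega_j$ for these $j$, and $w^\rho_j:=0$ otherwise. The first block gives the bounds on $S_\rho$, and the second gives $w_j^\rho\le3$. Finally, $\sum_\rho w_j^\rho\le L\omega_j+3\le4L\omega_j$. This proves \eqref{eq:frames}.

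\medskip\noindent{\bf Step 3: The matrices.}
For $i\in I_0$ and $j$ in the support of $w^\rho$, define
\[
G^\rho_{ij}:=(L\omega_i)^{1/p}\ip{u_i}{S_\rho^{-1}u_j},\qquad b_j^\rho:=w_j^\rho\ip{u_j}{\bar y}.
\]
These matrices do not depend on $y$, and they have $O(Rn)=O(M)$ columns in total. Since $\bar y=\sum_jb_j^\rho S_\rho^{-1}u_j$, we have $|(G^\rho b^\rho)_i|^p=L|\ip{A_i}y|^p$. By \eqref{eq:frames} and $p\ge1$,
\[
\frac1R\sum_\rho\|b^\rho\|_p^p\le\frac{3^{p-1}}R\sum_{\rho,j}w_j^\rho|\ip{u_j}{\bar y}|^p\le72\|Ay\|_p^p .
\]
On $I_0$ we have $1\le L\omega_i\le12$, so $(L\omega_i)^{2/p}\le12L\omega_i$. Hence column $j$ of $G^\rho$ has squared norm at most $12L\|S_\rho^{-1}u_j\|_2^2\le768L$. The squared entries of each $G^\rho$ therefore sum to $O(M)$.

It follows that for a large enough constant $C_0$, each $G^\rho$ has at most $M/8$ rows of norm greater than $C_0$. Call the other rows \emph{good} for $\rho$. Let $R_i$ be the number of $\rho$ for which $i$ is good, and let $I:=\{i\in I_0:R_i\ge R/2\}$. Double counting gives $|I_0\setminus I|\le M/4$, so $|I|\ge M/4$.

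For $i\in I$, let row $i$ of $K^\rho$ be $\kappa(R/R_i)^{1/p}$ times row $i$ of $G^\rho$ if $i$ is good for $\rho$, and zero otherwise. For a small enough constant $\kappa>0$, every $K^\rho$ is $L$-bounded. The vectors $c^\rho:=b^\rho/\kappa$ have both required properties.
\end{proof}

\section{Proof of the main result}

We first carry out one round of deletions.

\begin{lemma}\label{lem:oneround}
Let $A\in\R^{M\times n}$ with $20n\le M\le m$. In randomized time polynomial in $m$, and with failure probability at most $m^{-2}$, one can find $x\in[-1,1]^M$ with at least $M/16$ entries equal to $-1$ such that
\[
\Big|\sum_ix_i|\ip{A_i}y|^p\Big|\le C\sqrt{\frac nM}\;\|Ay\|_p^p\quad\forall y\in\R^n .
\]
\end{lemma}
\begin{proof}
The case $A=0$ is trivial. Otherwise we restrict to the row space, which can only decrease $n$, and assume that $A$ has rank $n$. Compute $I$ and $K^1,\dots,K^R$ by Proposition~\ref{prop:rep}. Let $\cA$ be the disjoint union of the sets of atoms of these matrices. By Proposition~\ref{prop:list},
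\[
\sum_{a\in\cA}e^{-\ell(a)}\le C_1M
\]
for a constant $C_1$. Since all costs are at least $1$, there is a constant $\lambda\ge6$ with
\[
\sum_{a\in\cA}e^{-\lambda^2\ell(a)/16}\le M/64\le|I|/16 .
\]

Let $B:=C_2\log m$ for a large constant $C_2$, and list the atoms of cost at most $B$. This takes polynomial time and fails with probability at most $Re^{-B}$. Run the algorithm of Theorem~\ref{thm:lm} in $\R^I$ on the listed vectors $v_a$, with thresholds $\lambda\sqrt{\ell(a)}$ and $\delta=1/M$. The conclusion of Theorem~\ref{thm:lm}(a) can be checked. Among $O(\log m)$ independent runs, one satisfies it with probability at least $1-m^{-3}$. Let $x$ be the output of the first such run.

By Theorem~\ref{thm:lm}(b), the probability that a given run violates \eqref{eq:pass} for some atom of cost greater than $B$ is at most
\[
\sum_{a\in\cA:\ \ell(a)>B}2e^{-2\ell(a)}\le2C_1Me^{-B}.
\]
Take a union bound over the runs. If $C_2$ is large enough, then with probability at least $1-m^{-2}$ the vector $x$ satisfies \eqref{eq:pass} for \emph{every} atom of every $K^\rho$.

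In that event, Proposition~\ref{prop:rep} and Theorem~\ref{thm:tests} give, for all $y$,
\begin{align*}
L\,\Big|\sum_{i\in I}x_i|\ip{A_i}y|^p\Big|&\le\frac1R\sum_\rho\big|\ip x{|K^\rho c^\rho|^p}\big|\\
&\le\frac CR\sum_\rho\Big(\sqrt L\,\|c^\rho\|_p^p+\frac{\|K^\rho c^\rho\|_p^p}{\sqrt L}\Big)\le C\sqrt L\,\|Ay\|_p^p .
\end{align*}
Dividing by $L$ gives the desired inequality. Now replace each entry of absolute value at least $1-\delta$ by its sign. This changes the sum by at most $\|Ay\|_p^p/M$. After negating $x$ if necessary, at least $|I|/4\ge M/16$ entries equal $-1$. Put $x_i:=0$ for $i\notin I$.
\end{proof}

The rounds are combined as in \cite{RR}. Theorem~\ref{thm:l1} is the case $p=1$ of Theorem~\ref{thm:lp}, and Theorem~\ref{thm:zon} follows from it.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $C_*\ge20$ be a large constant, and start with $D:=I_m$. While $D$ has more than $C_*n/\eps^2$ nonzero entries, apply Lemma~\ref{lem:oneround} to the rows of $DA$ with $D_{ii}\ne0$, and multiply each such $D_{ii}$ by $(1+x_i)^{1/p}$. If no run of the walk succeeds in some round, stop and return $D=0$.

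Let $M_t$ be the number of nonzero entries before round $t$. Then $M_{t+1}\le\frac{15}{16}M_t$. There are at most $m$ rounds, so all of them succeed with probability at least $1-\frac1m$. In that case, round $t$ changes $\|DAy\|_p^p$ by a factor between $1-\eps_t$ and $1+\eps_t$ for every $y$, where $\eps_t:=C\sqrt{n/M_t}$. The $M_t$ decrease geometrically and all exceed $C_*n/\eps^2$. Hence
\[
\sum_t\eps_t\le C\eps/\sqrt{C_*}\le\eps/2
\]
for $C_*$ large enough. The final matrix therefore satisfies
\[
(1-\eps)\|Ay\|_p^p\le\|DAy\|_p^p\le e^{\eps/2}\|Ay\|_p^p\le(1+\eps)\|Ay\|_p^p\quad\forall y\in\R^n .
\]
Taking $p$th roots gives \eqref{eq:def}.
\end{proof}

For reference, here is the complete procedure. The constructions in Sections~\ref{sec:approx} and~\ref{sec:norms} are used only in its analysis.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
{\sc Sparsification by listing atoms}\vspace{1mm}\hrule\vspace{2mm}
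{\bf Input:} $A\in\R^{m\times n}$ and $0<\eps\le1$.\\
Set $D:=I_m$. While $D$ has more than $C_*n/\eps^2$ nonzero entries:
\begin{enumerate}
\item[(1)] Compute $I$ and $K^1,\dots,K^R$ for the surviving rows of $DA$.
\item[(2)] List the atoms of cost at most $C_2\log m$ of each $K^\rho$, by repeated calls to $\textsc{Atom}(0)$.
\item[(3)] Use the Lovett--Meka walk to find a partial coloring $x$ of $I$ with $|\ip x{v_a}|\le\lambda\sqrt{\ell(a)}\,\|v_a\|_2$ for all listed atoms.
\item[(4)] Round the nearly integral entries of $x$, negate $x$ if necessary, and set $D_{ii}:=(1+x_i)^{1/p}D_{ii}$ for $i\in I$.
\end{enumerate}
\end{minipage}}
\end{center}

\end{document}
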